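\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\ua}{u_{\mathrm{app}}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}

\begin{document}

\title[Type II blow-up in dimensions four and higher]
{Type II blow-up for heat equations with exponential or supercritical power nonlinearity in dimensions four and higher}
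\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider $u_t-\eps\Delta u=f(u)$ in dimension $N\ge4$, on $\R^N$ or on any smooth bounded domain with Neumann or Dirichlet conditions. For $f(u)=e^u$ and $f(u)=e^u-1-au$, and for a dense set of exponents $\gamma\in(1,2)$, we construct nonnegative solutions that blow up at a single point with $\|e^{u(t)}\|_\infty\asymp(T-t)^{-\gamma}$. Thus the exponential heat equation admits type II blow-up, even in dimensions $4$ to $9$, where radially decreasing solutions are of type I. The same proof gives single-point type II blow-up for $f(u)=u^p$ and every $p>(N+1)/(N-3)$. Below the Joseph--Lundgren exponent, positive type II blow-up at a finite point was known only for two isolated powers. The singularity is produced by increasingly high transient peaks that run into the blow-up point from outside the self-similar region. For the Neumann problem with $f(u)=e^u-1-au$, $a>1$, the solutions lie on the threshold between decay and blow-up, at every diffusivity.
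\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Problem and main results}

Let $\Om$ be $\R^N$ or a smooth bounded domain in $\R^N$, and let $\eps>0$. We study nonnegative classical solutions of
\begin{equation}\label{eq:P}
\left\{
\begin{aligned}
 &u_t-\eps\Delta u=f(u)&&\text{in }\Om\times(0,T),\\
 &\partial_{\mathbf n}u=0\ \text{ (or }u=0)&&\text{on }\partial\Om\times(0,T),\\
 &u(\cdot,0)=u_0&&\text{in }\Om.
\end{aligned}
\right.
\end{equation}
The reaction is $f(u)=g(u)-au-b$, where $a\ge0$ and one of the following holds:
\begin{align*}
 &\text{(E)}\qquad g(u)=e^u,\quad 0\le b\le1;\\
 &\text{(P)}\qquad g(u)=u^p,\quad p>\frac{N+1}{N-3},\quad b=0.
\end{align*}
Case (E) contains the solid fuel ignition model $f(u)=e^u$ \cite{BE} and the model with heat loss $f(u)=e^u-1-au$.

A basic question is how much of the behavior of \eqref{eq:P} is dictated by the scalar equation $u'=f(u)$. For the planar Neumann problem with $f(u)=e^u-1-au$, Seo \cite{Seo} showed that large diffusion restores the scalar phase portrait on bounded subsets of $H^1$, with blow-up detected by the spatial mean. For a solution that does blow up, the first thing to ask is whether the scalar equation gives its rate. Set
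\[
 F(u)=\int_u^\infty\frac{ds}{g(s)},
 \qquad\text{that is,}\qquad
 F(u)=e^{-u}\quad\text{or}\quad F(u)=\frac{u^{1-p}}{p-1}.
\]
Solutions of $u'=g(u)$ satisfy $F(u(t))=T-t$. Blow-up in \eqref{eq:P} is said to be of \emph{type I} if $F(\|u(t)\|_\infty)\ge c(T-t)$ for some $c>0$, and of \emph{type II} otherwise.

The existence of type II blow-up for $u_t=\Delta u+e^u$, in any dimension, is recorded as an open problem in \cite{Souplet}. We show that it occurs in every dimension $N\ge4$, in every domain and at every diffusivity.

\begin{theorem}\label{thm:main}
Let $N\ge4$ and assume {\rm(E)} or {\rm(P)}. There is a dense set $\Gamma\subset(1,2)$, depending only on $g$, with the following property. For every $\gamma\in\Gamma$, $\eps>0$ and $X_0\in\Om$, there is a nonnegative $u_0\in C_c^\infty(\Om)$ such that the solution of \eqref{eq:P} blows up at a finite time $T$ and:
\begin{enumerate}
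\item for some constants $c,C>0$,
\begin{equation}\label{eq:rate}
 c(T-t)^\gamma\le F(\|u(t)\|_\infty)\le C(T-t)^\gamma\qquad(0\le t<T);
\end{equation}
\item $u$ stays bounded outside every neighborhood of $X_0$;
\item for some $d\in\{3,\dots,N-1\}$ and some smooth positive function $P$ on $\R^d$,
\[
 \lim_{t\uparrow T}\frac{F\bigl(u(X_0+\sqrt{\eps(T-t)}\,Y,t)\bigr)}{T-t}=P(Y')
\]
locally uniformly in $Y=(Y',Y'')\in\R^d\times\R^{N-d}$.
\end{enumerate}
In particular, the blow-up is of type II.
\end{theorem}

In the two cases, \eqref{eq:rate} reads
\[
 \|u(t)\|_\infty=\gamma\log\frac1{T-t}+O(1)
 \qquad\text{and}\qquad
 \|u(t)\|_\infty\asymp(T-t)^{-\gamma/(p-1)}.
\]
We obtain $\Gamma=\{\gamma\in(1,2):\gamma\mu\in\mathbb Q\}$, where $\mu>0$ is the principal eigenvalue of the linearization at the profile $P$. By (3), the solution grows at the scalar rate inside every backward paraboloid with vertex $(X_0,T)$. Hence convergence to a smooth self-similar profile does not imply type I blow-up.

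The second theorem locates these solutions in the phase space of the problem considered in \cite{Seo}.

\begin{theorem}\label{thm:threshold}
Let $N\ge4$, let $\Om$ be bounded, and consider the Neumann problem with $f(u)=e^u-1-au$, $a>1$. Given $\gamma\in\Gamma$, $\eps>0$, $X_0\in\Om$ and $\delta_0>0$, the datum in Theorem~\ref{thm:main} can be chosen so that:
\begin{enumerate}
\item $\|u_0\|_{H^1}\le\delta_0$, and the spatial mean of $u(t)$ is at most $\delta_0$ for all $t<T$;
\item the solution with datum $\vartheta u_0$ is global and tends to $0$ exponentially in $L^\infty(\Om)$ if $0\le\vartheta<1$, and blows up in finite time if $\vartheta\ge1$.
\end{enumerate}
\end{theorem}

In the planar large-diffusion regime of \cite{Seo}, a solution separating decay from blow-up converges to the positive constant equilibrium. For $N\ge4$ such a solution can instead blow up faster than any solution of the scalar equation, however large $\eps$ is.

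\subsection{Relation to previous work}

For $f(u)=e^u$, type I blow-up was proved by Friedman and McLeod \cite{FM} for time-increasing solutions of the Dirichlet problem. Fila and Pulkkinen \cite{FP} proved it for radially decreasing solutions in a ball when $3\le N\le9$, and Fujishima and Kan \cite{FK} extended their result to a large class of reactions. Theorem~\ref{thm:main} shows that the symmetry hypothesis cannot be dropped when $4\le N\le9$. We know of no earlier type II example for this equation.

For $f(u)=u^p$, blow-up is of type I when $p<p_S=(N+2)/(N-2)$ \cite{GK,Quittner}. Let $p_{JL}$ be the Joseph--Lundgren exponent, which is infinite for $N\le10$ and always exceeds $(N+1)/(N-3)$. For $p\ge p_{JL}$, type II solutions were constructed by Herrero and Vel\'azquez \cite{HV} and later in \cite{Seki,Collot,CMR}. For $p_S<p<p_{JL}$, Matano and Merle \cite{MM04} excluded radial type II blow-up in a ball, and under further hypotheses in $\R^N$. They also showed that radial type II blow-up is characterized by a singular limit in similarity variables \cite{MM09}. By Theorem~\ref{thm:main}(3), this characterization fails without symmetry.

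In the range $p_S<p<p_{JL}$, nonradial type II blow-up at finite points was known for two powers. Del Pino, Musso and Wei \cite{DMW} treated $p=(N+1)/(N-3)$, $N\ge7$, in special domains. The case $p=3$, $N\ge5$, is due to del Pino, Lai, Musso, Wei and Zhou \cite{DLMWZ} and del Pino, Musso, Wei and Zhou \cite{DMWZ}. Both powers are Sobolev critical in a lower dimension, and the solutions concentrate an Aubin--Talenti bubble.

Recently Quittner and Souplet \cite{QS26} obtained type II blow-up on $\R^N$ for every $p>p_S$, with blow-up at spatial infinity. They place infinitely many transient peaks very far from one another. Our construction shares with theirs the idea that a solution slightly below an incompletely blowing up solution reaches a high maximum and then subsides. Here the peaks belong to a single structure that collapses to a finite point, so their interaction cannot be removed by separating them.

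Two other works are close to ours. Merle, Rapha\"el and Szeftel \cite{MRS} perturbed a three-dimensional self-similar solution in $\R^4$, for $p>5$, and obtained anisotropic type I blow-up. In their solution the blow-up of the outer cross-sections is delayed, whereas in ours it is advanced and then aborted. The resulting geometry resembles the degenerate neckpinches of mean curvature flow constructed by Angenent and Vel\'azquez \cite{AV}.

Several of our tools are classical. Nonconstant self-similar profiles were found by shooting in \cite{ET,Lepin}, and their continuation past blow-up was studied in \cite{LT,GV}. We include a short existence proof that gives the properties we need. The unknown $F(u)$ is used systematically in \cite{FI}, and adding a constant to it is the truncation device of \cite{BCMR}. Expansions in powers and logarithms of the distance to a blow-up surface appear in \cite{KL}. The final topological argument is of the kind used in \cite{Bressan,HV,MZ}. Threshold solutions along rays go back to \cite{NST}.

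\subsection{Strategy of the proof and organization of the paper}

Write $X=(x,z)\in\R^d\times\R^{N-d}$ and put the blow-up at $(X,t)=(0,0)$.

\emph{The mechanism.} In $\R^d$ there is a self-similar blow-up solution whose final profile lies below the singular steady state. We place a copy of it in each cross-section $\{z=\text{const}\}$, timed to blow up at $t=-|z|^m$, and lower that copy by $|z|^k$ times its most unstable mode. This mode grows like $\tau^{-\mu}$, where $\tau=-t-|z|^m$. For $z\ne0$ it therefore stops the blow-up when $\tau\approx|z|^{k/\mu}$. At that moment $F(u)\approx|z|^{k/\mu}$ and $|t|\approx|z|^m$, which gives \eqref{eq:rate} with $\gamma=k/(m\mu)$.

\emph{Ahead of the peak.} Diffusion in $z$ has relative size $|z|^{2m-2}/\tau$, and is a perturbation if $k/\mu<2m-2$. The instability amplifies its effect, so we first remove it to high order by a finite expansion. The remainder is controlled by spectral projections where $|X|\lesssim\sqrt{|t|}$, and by the maximum principle elsewhere. No nondegeneracy of the profile is needed.

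\emph{Through the peak.} We do not describe the solution while it peaks and subsides. An explicit supersolution bounds it there, and this bound suffices to close the estimates ahead of the peak.

Section~\ref{sec:prelim} constructs the profile and studies its linearization. Section~\ref{sec:approx} builds the approximate solution, and Section~\ref{sec:barrier} the supersolution. Theorems~\ref{thm:main} and~\ref{thm:threshold} are proved in Sections~\ref{sec:trap} and~\ref{sec:threshold}. Section~\ref{sec:conclusion} lists some remaining questions.

\section{Analytical framework}\label{sec:prelim}

Since $\Om$ is arbitrary, a translation and a dilation reduce both theorems to $\eps=1$ and $X_0=0$. We use the standard theory of \eqref{eq:P} for bounded data: local existence, continuous dependence, comparison, and continuation while the solution is bounded \cite{QSbook}. Because $f(0)\ge0$ and $f\le g$ on $[0,\infty)$, solutions with nonnegative data satisfy
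\begin{equation}\label{eq:sub}
 u\ge0,\qquad u_t-\Delta u\le g(u).
\end{equation}
We write $\jap y=(1+|y|^2)^{1/2}$, and fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$.

\subsection{The scalar lifetime as an unknown}

Set $\alpha=0$ in case (E), $\alpha=1/(p-1)$ in case (P), and $q=1+\alpha$. The function $F$ is decreasing and convex, and $g'F=q$. In case (P) we put $F(0)=\infty$. Define
\[
 \cQ[v]=v_t-\Delta v+q\frac{|\nabla v|^2}{v}+1 .
\]
The chain rule gives
\begin{equation}\label{eq:Q}
 \cQ[F(u)]=-\frac{u_t-\Delta u-g(u)}{g(u)} .
\end{equation}
Hence $F^{-1}(v)$ is a supersolution of $u_t-\Delta u=g(u)$ whenever $v>0$ and $\cQ[v]\le0$.

Let $d$ be the least integer larger than $2+4\alpha$. Our hypotheses say that $2+4\alpha<N-1$, so $3\le d\le N-1$. In case (E), $d=3$. The singular steady state in $\R^d$ is
\[
 W_*(r)=F^{-1}(A_*r^2),\qquad A_*=\frac1{2d-4q}>0 .
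\]
By the choice of $d$,
\[
 (d-2-4\alpha)^2\le1<8(d-2-2\alpha).
\]
In case (P), this inequality and $d>2+4\alpha$ say that $p$ lies strictly between the Sobolev and Joseph--Lundgren exponents of dimension $d$. We use the following theorem of Joseph and Lundgren \cite{JL}. For such $p$, and for $g(u)=e^u$ with $3\le d\le 9$, the regular radial solution of $\Delta u+g(u)=0$ in $\R^d$ with $F(u(0))=1$ crosses $W_*$ infinitely many times. In case (P) it is positive.

\subsection{A self-similar profile below the singular steady state}

Put $Z=g(W)F(W)$, so that $Z=1$ in case (E) and $Z=\alpha W$ in case (P). The profile equation is
\begin{equation}\label{eq:profile}
 \Delta W-\tfrac12y\cdot\nabla W+g(W)-Z=0\qquad(y\in\R^d).
\end{equation}

\begin{lemma}\label{lem:profile}
Equation \eqref{eq:profile} has a smooth radial solution $W$, positive in case {\rm(P)}, such that $P=F(W)$ satisfies, for some $A>A_*$,
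\begin{equation}\label{eq:P-asym}
 \bigl|\nabla^j\bigl(P-A|y|^2\bigr)\bigr|\le C\jap y^{-j}\qquad(j=0,1,2).
\end{equation}
\end{lemma}

\begin{proof}
In case (P), extend $g$ as an odd function. Regular radial solutions exist for all $r\ge0$. Indeed, their energy is the sum of $W'^2/2$ and a potential that is bounded below, and its derivative is at most $rW'^2/2$.

Set $\omega=W-W_*$ in case (E) and $\omega=W/W_*-1$ in case (P). In case (P) we consider $\omega$ only up to the first zero of $W$. Then
\begin{equation}\label{eq:omega}
 (\varrho\,\omega')'+\varrho\,r^{-2}\mathfrak n(\omega)=0,
 \qquad\varrho=r^{d-1-4\alpha}e^{-r^2/4},
\end{equation}
where $A_*\mathfrak n(\omega)=e^\omega-1$ or $A_*\mathfrak n(\omega)=\alpha\bigl((1+\omega)^p-1-\omega\bigr)$, respectively. The function $\omega$ is negative near $r=0$, and its zeros are simple. For $\omega<0$ we have $0<-\mathfrak n(\omega)\le C\min\{1,|\omega|\}$, and in case (P) also $-\mathfrak n(\omega)\le C(1+\omega)$.

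Let $\Sigma$ be the set of values $W(0)\ge F^{-1}(1)$ for which $\omega$ has at least three zeros. The constant solution $F^{-1}(1)$ gives only one zero, so $\Sigma$ is open in $\R$. As $W(0)\to\infty$, the natural rescaling of $W$ at length $\sqrt{F(W(0))}$ converges in $C^1_{\rm loc}$ to the regular steady state, while $W_*$ is unchanged. By the Joseph--Lundgren theorem, $\Sigma$ is nonempty.

Let $W(0)\in\Sigma$, and let $r_1<r_2<r_3$ be the first three zeros. On $(r_2,r_3)$ we have $\omega<0$, so $\varrho\omega'$ increases and $\omega$ has a unique critical point $\hat r$ there. Thus
\begin{equation}\label{eq:omega-int}
 \omega'(r)=\frac1{\varrho(r)}\int_r^{\hat r}\varrho(s)s^{-2}\mathfrak n(\omega(s))\,ds
 \qquad(r_2\le r<\hat r).
\end{equation}
For $r\ge1$ one has $\varrho(r)^{-1}\int_r^\infty\varrho s^{-2}ds\le Cr^{-3}$. If $r_2\ge1$, integration of \eqref{eq:omega-int} therefore gives $|\omega(\hat r)|\le Cr_2^{-2}|\omega(\hat r)|$. Hence $r_2$ is bounded on $\Sigma$.

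Now let $W$ be the solution with $W(0)=\inf\Sigma\notin\Sigma$. Approximate it by solutions from $\Sigma$ along which $r_1,r_2,\hat r,r_3$ converge in $(0,\infty]$, and denote the limits by the same letters. In case (P), $W$ is nonnegative on $[0,r_3)$, and hence positive there by uniqueness. Since the zeros of $\omega$ are simple, $r_1<r_2<r_3$. Since $W(0)\notin\Sigma$, it follows that $r_3=\infty$ and $\omega<0$ on $(r_2,\infty)$. If $\hat r$ were finite, $\varrho\omega'$ would eventually exceed a positive constant, and $\omega$ would become positive. So $\hat r=\infty$, and \eqref{eq:omega-int} holds for $W$ by dominated convergence.

In particular, $\omega$ decreases on $(r_2,\infty)$. For large $r$ we have $|\omega'|\le Cr^{-3}$, and in case (P) also $|\omega'|\le Cr^{-3}(1+\omega)$. Hence $\omega$ has a finite limit $\omega_\infty<0$, with $\omega_\infty>-1$ in case (P). One integration by parts in \eqref{eq:omega-int} gives $\omega'=2r^{-3}\mathfrak n(\omega)+O(r^{-5})$. Then \eqref{eq:omega} gives $\omega''=O(r^{-4})$. Since $P=A_*r^2e^{-\omega}$ or $P=A_*r^2(1+\omega)^{1-p}$, the lemma follows.
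\end{proof}

From now on $W$, $P$ and $Z$ refer to this solution. For $x\in\R^d$ and $\tau>0$, set
\[
 V(x,\tau)=\tau P(x/\sqrt\tau),\qquad U=F^{-1}(V).
\]
Then $-U_\tau=\Delta_xU+g(U)$. By \eqref{eq:P-asym}, $P\asymp\jap y^2$, $Z\asymp\jap y^{-2\alpha}$, and
\begin{equation}\label{eq:V}
\begin{gathered}
 V\asymp|x|^2+\tau,\qquad\bigl|V-A|x|^2\bigr|\le C\tau,\qquad|\nabla_xV|\le C|x|,\\
 |\nabla_x^2V|+|V_\tau|+\tau|V_{\tau\tau}|\le C .
\end{gathered}
\end{equation}
Convexity of $F$ gives, whenever $W+\psi$ lies in the domain of $F$,
\begin{equation}\label{eq:convex}
 F(U+\tau^{-\alpha}\psi)=\tau F(W+\psi)\ge V\,(1-\psi/Z).
\end{equation}
Here $W$ and $Z$ are evaluated at $y=x/\sqrt\tau$.

\subsection{The linearized operator}

Let $L^2_\rho$ and $H^1_\rho$ be the spaces with weight $\rho=e^{-|y|^2/4}$. The operator
\[
 L=\Delta-\tfrac12y\cdot\nabla-\alpha+g'(W),\qquad g'(W)=q/P,
\]
is a bounded perturbation of the Ornstein--Uhlenbeck operator. It is therefore self-adjoint in $L^2_\rho(\R^d)$ and has compact resolvent. Let $\mu$ be its largest eigenvalue and $\phi$ a corresponding positive radial eigenfunction.

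Let $\cP$ be the algebra of smooth radial functions on $\R^d$ that grow at most polynomially, together with each of their derivatives. Differentiating the radial form of \eqref{eq:profile} shows that $W$ and all $g^{(j)}(W)$ belong to $\cP$.

\begin{lemma}\label{lem:linear}
\begin{enumerate}
\item If $\psi$ is a radial function in the domain of $L$ and $(L-\nu)\psi\in\cP$ for some $\nu\in\R$, then $\psi\in\cP$. In particular, $\phi\in\cP$.
\item One has $\mu>0$ and $\phi\le CZ$.
\item For each $\sigma>0$ there is a smooth function $\Phi\asymp e^{|y|}$ with $|\nabla\Phi|+|\nabla^2\Phi|\le C\Phi$ such that
\[
 L\Phi\le\mu(1+\sigma/2)\Phi\quad\text{in }\R^d,
 \qquad L\Phi/\Phi\to-\infty\quad(|y|\to\infty).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Recall that $\int|y|^2\varphi^2\rho\le C\int(|\nabla\varphi|^2+\varphi^2)\rho$ for $\varphi\in H^1_\rho$. For large $R$, the quadratic form of $\nu-L$ is therefore positive on functions vanishing in $B_R$. Testing with a positive part shows that $L-\nu$ obeys the comparison principle for $H^1_\rho$ functions on $\{|y|>R\}$.

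If $K$ and $R$ are large, then $(L-\nu)|y|^K\le-|y|^K$ on this set, and comparison gives $|\psi|\le C\jap y^K$. Interior estimates on balls of radius $1/\jap y$ bound the derivatives. This proves (1).

In both cases $LZ=Z/P>0$. Pairing with $\phi$ gives $\mu>0$. Moreover $(L-\mu)Z\le0$ for large $|y|$, so comparison gives $\phi\le CZ$.

Finally, $Le^{\jap y}\le(C-|y|/2)e^{\jap y}$. Hence $\Phi=\phi+c\,e^{\jap y}$ satisfies (3) if $c>0$ is small.
\end{proof}

\section{The approximate solution ahead of the peak}\label{sec:approx}

\subsection{Parameters and coordinates}

Fix $\gamma\in(1,2)$ with $\gamma\mu\in\mathbb Q$. Choose an even integer $m\ge4$ such that $k=m\gamma\mu$ is an even integer and $\gamma<2-2/m$. Set
\[
 \beta=m\gamma=\frac k\mu,\qquad
 \kappa=\frac{2m-2}{\beta}-1,\qquad
 \lambda=\frac k2-\mu,\qquad
 \sigma=\min\Bigl\{\frac13,\frac{\kappa}{6\lambda}\Bigr\}.
\]
Then $m<\beta<2m-2$, $\lambda>0$, and
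\begin{equation}\label{eq:kappa}
 0<\kappa<\frac{m-2}\beta<1-\frac2\beta .
\end{equation}
Let $\Phi$ be given by Lemma~\ref{lem:linear} for this $\sigma$.

We shift time so that the solution starts at $t_0<0$ and blows up at $t=0$. Two small parameters remain: first $\theta>0$ is chosen small, and then $|t_0|$ is chosen small depending on $\theta$. All statements below are made under this convention. Constants $c,C$ are independent of $\theta$ and $t_0$, while $c_\theta,C_\theta$ may depend on $\theta$. The symbol $o(1)$ denotes a quantity that tends to zero as $t_0\uparrow0$ for fixed $\theta$, uniformly in all other variables.

For $X=(x,z)\in\R^d\times\R^{N-d}$, put
\[
 \tau=-t-|z|^m,\qquad\ell=|z|^\beta .
\]
Considering separately $|z|^m\le|t|/2$ and $|z|^m>|t|/2$, we find
\begin{equation}\label{eq:tau-ell}
 \tau_++\ell\ge c|t|^\gamma\qquad(-1\le t<0).
\end{equation}
Where $\tau>0$, put
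\[
 y=\frac x{\sqrt\tau},\qquad
 \xi=(|z|^2+\tau)^{k/2}\tau^{-\mu},\qquad
 \varpi=\frac{\tau}{|z|^2+\tau}=\xi^{-2/k}\tau^{1-2/\beta}.
\]
The quantity $\xi$ measures the unstable mode. For $j=1,2,3$, define
\[
 \cD_j=\bigl\{(X,t):\ t_0\le t<0,\ \ \tau>0,\ \ \xi\le j,\ \ |y|\le j\log^2\tau\bigr\}.
\]
Since $\xi\ge(\ell/\tau)^\mu$, the following bounds hold in $\cD_3$:
\begin{equation}\label{eq:D}
 \ell\le3^{1/\mu}\tau,\qquad
 c|t|^\gamma\le\tau\le|t|,\qquad
 |X|\le C|t|^{1/m},\qquad
 \xi\ge\tau^\lambda,\qquad
 \varpi\le\xi^{-2/k}\tau^\kappa .
\end{equation}
In particular, $\cD_j\cap\{t\le t_1\}$ is a compact subset of $\Om\times[t_0,t_1]$ for each $t_1<0$.

We regard $U$ and $V$ as functions of $(X,t)$. Then $U=\tau^{-\alpha}W_0$, where $W_0=W(y)-\log\tau$ in case (E) and $W_0=W(y)$ in case (P). On functions of the independent variables $(y,z,\tau)$, define
\begin{align*}
 E&=\tau\partial_\tau-\tfrac12y\cdot\nabla_y-\alpha,
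 \qquad\qquad\cM=-\tau\partial_\tau-L,\\
 \cT&=-m|z|^{m-2}\bigl(2z\cdot\nabla_z+m+N-d-2\bigr)E
      +m^2|z|^{2m-2}\tau^{-1}(E-1)E .
\end{align*}
At fixed $(x,z)$ one has $\partial_\tau(\tau^{-\alpha}\psi)=\tau^{-\alpha-1}E\psi$. The chain rule then gives
\begin{equation}\label{eq:K}
 \cK\psi:=\tau^{\alpha+1}\bigl(\partial_t-\Delta_X-g'(U)\bigr)(\tau^{-\alpha}\psi)
 =\cM\psi-\tau\Delta_z\psi-\cT\psi .
\end{equation}
For $u=U+\tau^{-\alpha}\psi$, the residual $\tau^{\alpha+1}(u_t-\Delta u-f(u))$ equals
\begin{equation}\label{eq:F}
 \cF(\psi)=\cK\psi-\cT W_0+\tau(aW_0+a\psi+b)-\cN(\psi),
\end{equation}
where $\cN(\psi)=g(W+\psi)-g(W)-g'(W)\psi$.

\subsection{Expansion to high order}

\begin{lemma}\label{lem:expansion}
There is a finite sum $\Psi$, independent of $\theta$ and $t_0$, of terms
\begin{equation}\label{eq:monomial}
 |z|^{2i}\tau^j(\log\tau)^l\varphi(y)
 \qquad(i,l\in\mathbb N_0,\ j\in\mathbb Z,\ \varphi\in\cP)
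\end{equation}
with $2i/\beta+j\ge\kappa$, such that
\begin{equation}\label{eq:Psi}
 |\Psi|\le\tau^{\kappa/2}Z,\qquad|\cF(\Psi)|\le\tau^{\kappa/2}\xi\qquad\text{in }\cD_3 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\cA_r$ be the span of the terms \eqref{eq:monomial} with $2i/\beta+j\ge r$. Then $\cA_r\cA_{r'}\subset\cA_{r+r'}$ and $W_0\in\cA_0$. By \eqref{eq:D}, each element of $\cA_r$ is $O(\tau^r|\log\tau|^C)$ in $\cD_3$. The operators $E$ and $z\cdot\nabla_z$ preserve $\cA_r$. By \eqref{eq:kappa} and the definition of $\kappa$, the operators $\tau\Delta_z$, $\cT$ and multiplication by $\tau$ map $\cA_r$ into $\cA_{r+\kappa}$.

We claim that $\cM$ maps $\cA_r$ onto itself. Write $\varsigma=\log\tau$ and fix $i,j$. We must solve
\[
 (\partial_\varsigma+L+j)H=H_0
\]
in polynomials in $\varsigma$ with coefficients in $\cP$. By Lemma~\ref{lem:linear}, the radial kernel of $L+j$ is contained in $\cP$. We may therefore treat the kernel and its orthogonal complement separately. On the kernel, integrate in $\varsigma$. On the complement, take the finite sum
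\[
 H=\sum_{l\ge0}(-1)^l(L+j)^{-l-1}\partial_\varsigma^lH_0 ,
\]
whose coefficients lie in $\cP$ by the same lemma. This proves the claim.

Fix an integer $n$ with $n\kappa>\lambda+\kappa$. Let $\cF_n$ be obtained from \eqref{eq:F} by replacing $\cN(\psi)$ with $\sum_{l=2}^ng^{(l)}(W)\psi^l/l!$. Then $\cF_n(0)\in\cA_\kappa$. Suppose that $\Psi\in\cA_\kappa$ and $\cF_n(\Psi)\in\cA_r$ with $r\ge\kappa$. Choose $\Psi'\in\cA_r$ with $\cM\Psi'=-\cF_n(\Psi)$. The mapping properties above give $\cF_n(\Psi+\Psi')\in\cA_{r+\kappa}$. After finitely many steps we obtain $\Psi\in\cA_\kappa$ with $\cF_n(\Psi)\in\cA_{n\kappa}$.

In $\cD_3$ we have $Z\ge c|\log\tau|^{-4\alpha}$, which gives the first bound in \eqref{eq:Psi}. Taylor's formula then gives $|\cF(\Psi)|\le C\tau^{n\kappa}|\log\tau|^C$. The second bound follows because $\xi\ge\tau^\lambda$.
\end{proof}

We now insert the unstable mode. Set
\begin{equation}\label{eq:uapp}
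 S=\tau^{-\mu}\sum_{j=0}^{k/2}\frac{(-\tau)^j}{j!}\Delta_z^j|z|^k,
 \qquad
 \ua=U+\tau^{-\alpha}(\Psi-\theta S\phi).
\end{equation}

\begin{lemma}\label{lem:mode}
In $\cD_3$,
\[
 |S|\le C\xi,\qquad S=\xi+o(1),\qquad|\cK(S\phi)|\le\tau^{\kappa/2}\xi,
 \qquad cZ\le\tau^\alpha\ua\le C|\log\tau| .
\]
\end{lemma}

\begin{proof}
Both $\tau^\mu S$ and $\tau^\mu\xi$ are homogeneous polynomials of degree $k/2$ in $(|z|^2,\tau)$, and they agree at $\tau=0$. Hence $|S-\xi|\le C\xi\varpi\le C\tau^\kappa$. Also, $S$ and its iterated derivatives by $z\cdot\nabla_z$ and $\tau\partial_\tau$ are $O(\xi)$.

Since $(\partial_\tau+\Delta_z)(\tau^\mu S)=0$ and $L\phi=\mu\phi$, we have $\cK(S\phi)=-\cT(S\phi)$. The coefficients $|z|^{m-2}$ and $|z|^{2m-2}/\tau$ of $\cT$ are $O(\tau^\kappa)$ in $\cD_3$, which gives the third bound.

Finally, $|\Psi-\theta S\phi|\le C\theta Z$ by Lemma~\ref{lem:linear}(2). In case (P) this proves the last assertion. In case (E) we use in addition that $U=-\log V$ and $c\tau\le V=o(1)$.
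\end{proof}

\section{A barrier through the peak}\label{sec:barrier}

The barrier passes from the self-similar solution $V$ to the stationary function $A|x|^2$ just before $\tau=0$. The inequality $A>A_*$ is what allows it to continue for $\tau\le0$. We set
\[
 \eta=\theta^{5/4}.
\]
As $\theta$ is small, $\eta\le1/2$ and $(1-\eta)A\ge(1+\eta)A_*$.

\subsection{Construction}

\begin{proposition}\label{prop:barrier}
There is $t_*\in(0,1/2]$, depending on $\theta$ but not on $t_0$, and a continuous function $\underline v$ on $\R^N\times[t_0,t_*]$ with the following properties.
\begin{enumerate}
\item It is of class $C^{2,1}$ for $t<0$ and for $t\ge0$, and $\cQ[\underline v]\le-\eta/4$ wherever $\underline v>0$.
\item $c_\theta\min\{1,|x|^2+\tau_++\ell\}\le\underline v\le1$.
\item It is independent of $X$ outside a compact subset of $\Om$.
\item $\underline v=(1-\eta)V+2\eta(\tau+\ell)$ in $\cD_3$.
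\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the cross-sections.} Let $\cQ_x$ be the operator $\cQ$ with all $z$-derivatives omitted. For $\delta>0$, put
\[
 \widetilde V=V-\chi\Bigl(\frac\tau{\delta\ell}\Bigr)\bigl(V-A|x|^2\bigr).
\]
This is understood as $A|x|^2$ when $\tau\le\delta\ell$, and it equals $V$ when $\tau>2\delta\ell$. By \eqref{eq:V},
\[
 \widetilde V\ge c|x|^2,\qquad|\nabla_x\widetilde V|\le C|x|,\qquad
 |\partial_t\widetilde V|+|\Delta_x\widetilde V|\le C,
\]
with constants independent of $\delta$. Hence $\cQ_x[\widetilde V]\le M$ for $x\ne0$, where $M>0$ does not depend on $\delta$.

Take $\delta=\eta/(3M+3)$. Choose a smooth function $h$ on $\R$ with $0\le h'\le M+1$ and
\[
\begin{gathered}
 h'=0\ \text{ on }(-\infty,0],\qquad
 h'=M+1\ \text{ on }[\delta,2\delta],\qquad
 h'\ge2\eta\ \text{ on }[2\delta,3\delta],\\
 h(r)=2\eta(r+1)\quad\text{for }r\ge3\delta .
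\end{gathered}
\]
Then $h\ge h(0)\ge\eta$. Define
\[
 v_1=(1-\eta)\widetilde V+\ell\,h(\tau/\ell).
\]
Where $\tau>3\delta\ell$, this is $(1-\eta)V+2\eta(\tau+\ell)$. That region contains $\cD_3$ and a neighborhood of $\{z=0,\ t<0\}$. For $t\ge0$ we have $v_1=(1-\eta)A|x|^2+h(0)\ell$. These formulas define $v_1$ at $z=0$. Since $\beta>2$, the function $v_1$ is continuous, and it is $C^{2,1}$ for $t<0$ and for $t\ge0$. Moreover,
\[
 c_\theta(|x|^2+\tau_++\ell)\le v_1\le C(|x|^2+\tau_++\ell).
\]

Adding a positive function that does not depend on $x$ decreases the gradient term in $\cQ_x$. Therefore, for $x\ne0$,
\[
 \cQ_x[v_1]\le(1-\eta)\cQ_x[\widetilde V]+\eta-h'(\tau/\ell).
\]
If $\tau>2\delta\ell$, then $\cQ_x[\widetilde V]=0$ and $h'\ge2\eta$. If $\delta\ell<\tau\le2\delta\ell$, then $\cQ_x[\widetilde V]\le M$ and $h'=M+1$. If $\tau\le\delta\ell$, then $\cQ_x[\widetilde V]=1-A/A_*$ and $h'\ge0$. In all three cases $\cQ_x[v_1]\le-\eta$. By continuity this also holds at $x=0$, wherever $v_1>0$.

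\emph{Step 2: the derivatives in $z$.} View $v_1$ as a function of $(x,\tau,\ell)$. By \eqref{eq:V}, its first derivatives in $(\tau,\ell)$ are bounded by $C_\theta$, and its second derivatives in $(\tau,\ell)$ by $C_\theta/\ell$. For $|z|\le1$, the gradients of $\tau$ and $\ell$ are $O(|z|^{m-1})$ and their Laplacians are $O(|z|^{m-2})$. Since $v_1\ge\eta\ell$, we obtain, in the original variables,
\[
 |\Delta_zv_1|+q\frac{|\nabla_zv_1|^2}{v_1}
 \le C_\theta\bigl(|z|^{m-2}+|z|^{2m-2-\beta}\bigr).
\]
Both exponents are positive. We may thus choose $r_0$ and $t_*$, depending on $\theta$, so that $B_{2r_0}\subset\Om$, and so that $v_1\le1$ and $\cQ[v_1]\le-\eta/2$ for $|X|\le r_0$, $|t|\le t_*$.

\emph{Step 3: localization.} Let $\chi_1=\chi(2|X|/r_0)$ and $\chi_2=1-\chi(4|X|/r_0)$, and put
\[
 v_2=\chi_1v_1+1-\chi_1 .
\]
For $|X|\ge r_0/4$ and $|t|\le t_*$, we have $v_2\ge c_\theta$ and $|\partial_tv_2|+|\nabla v_2|+|\Delta v_2|\le C_\theta$. Since $v_2=v_1$ in $B_{r_0/2}$ and $\chi_2=1$ outside this ball, there is $K=K(\theta)$ with $\cQ[v_2]\le-\eta/2+K\chi_2$. Set
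\[
 \underline v=v_2-K(t-t_0)\chi_2 .
\]
The correction vanishes in $B_{r_0/4}$. If $t_*$ is small and $|t_0|\le t_*$, then
\[
 \cQ[\underline v]\le\cQ[v_2]-K\chi_2+C_\theta t_*\le-\eta/4
\]
for $t_0\le t\le t_*$, and (2) and (3) hold. Property (4) follows because $|X|<r_0/4$ in $\cD_3$.
\end{proof}

For $t<0$ we write $\overline u=F^{-1}(\underline v)$. By \eqref{eq:Q}, this is a nonnegative supersolution of $u_t-\Delta u=g(u)$. By (3), it is a supersolution for each of the boundary conditions under consideration.

\subsection{Matching with the approximate solution}

Fix $R_0$ such that $P\ge4(1+3^{1/\mu})$ for $|y|\ge R_0$. Define the \emph{core}
\[
 \cC=\bigl\{(X,t)\in\cD_1:\ \xi<1,\ |y|<R_0\bigr\}.
\]

\begin{lemma}\label{lem:match}
In $\cD_3\setminus\cC$ one has $\ua+\theta^{4/3}\tau^{-\alpha}Z<\overline u$.
\end{lemma}

\begin{proof}
By \eqref{eq:convex} and Lemmas~\ref{lem:expansion} and~\ref{lem:mode},
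\[
 \frac{F(\ua+\theta^{4/3}\tau^{-\alpha}Z)}V\ge1+\theta\xi\frac\phi Z-\theta^{4/3}-o(1).
\]
By Proposition~\ref{prop:barrier}(4) and \eqref{eq:D},
\[
 \frac{\underline v}V\le1-\eta+\frac{2\eta(1+3^{1/\mu})}P .
\]
If $|y|\ge R_0$, the last expression is at most $1-\eta/2$, and we use $\theta^{4/3}\ll\eta$. If $|y|<R_0$, then $\xi\ge1$ and $\phi/Z\ge c$. In this case the last expression is at most $1+C\eta$, and we use $\eta\ll\theta$.
\end{proof}

\section{Trapping and type II blow-up}\label{sec:trap}

\subsection{Initial data and trapped solutions}

Introduce the similarity variables $s=-\log|t|$ and $Y=X/\sqrt{|t|}=(Y',Y'')$, and write $s_i=-\log|t_i|$. For $|Y|\le3s$,
\begin{equation}\label{eq:parabolic}
 \frac\tau{|t|}=1-|t|^{m/2-1}|Y''|^m=1+O(s^me^{-s}),
 \qquad|y|\le2|Y|,\qquad\xi\le C\jap Y^ke^{-\lambda s}.
\end{equation}
Hence the region $\{|Y|\le3s,\ s\ge s_0\}$ is contained in $\cD_1$. The operator
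\[
 \cL=\Delta_Y-\tfrac12Y\cdot\nabla_Y-\alpha+q/P(Y')
\]
is self-adjoint and bounded above in $L^2_\rho(\R^N)$, and has compact resolvent. We denote the norm of this space by $\|\cdot\|$. Fix $\nu$ such that
\begin{equation}\label{eq:nu}
 (1+\sigma)\lambda<\nu<(1+3\sigma)\lambda,\qquad-\nu\notin\operatorname{spec}\cL .
\end{equation}
Let $\Pi$ be the orthogonal projection onto the positive spectral subspace $\mathcal H$ of $\cL+\nu$. This subspace is nontrivial and finite dimensional. Since $C_c^\infty(\R^N)$ is dense, there is a linear map $J:\mathcal H\to C_c^\infty(\R^N)$ with $\Pi J=\mathrm{Id}$.

For $\zeta$ in the closed unit ball $\mathbb B$ of $\mathcal H$, let $u$ be the solution with
\begin{equation}\label{eq:data}
 u(X,t_0)=\chi(2\xi-3)\,\chi\Bigl(\frac{2|y|}{\log^2\tau}-3\Bigr)\ua(X,t_0)
 +|t_0|^{\nu-\alpha}(J\zeta)(Y).
\end{equation}
The first term is extended by zero outside $\cD_3$, and it equals $\ua$ in $\cD_2$. The second is supported in a fixed ball in $Y$ and is $o(1)\tau^{-\alpha}Z$. By Lemma~\ref{lem:mode}, the datum is nonnegative and belongs to $C_c^\infty(\Om)$. By Lemma~\ref{lem:match},
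\begin{equation}\label{eq:data-barrier}
 u\le\overline u\qquad\text{outside $\cC$, at }t=t_0 .
\end{equation}

Define the remainder in $\cD_3$, and its localization in similarity variables, by
\[
 w=\tau^\alpha(u-\ua),\qquad
 \widetilde w=|t|^\alpha(u-\ua),\qquad
 \widehat w=e^{\nu s}\chi(|Y|/s)\,\widetilde w .
\]
Thus $\widehat w(s_0)=J\zeta$. In $\cD_2$, set
\begin{equation}\label{eq:B}
 B=\theta^{3/2}G(\xi)\Phi(y),\qquad G(\xi)=\frac{\xi^{1+\sigma}}{2-\xi},
\end{equation}
with $B=\infty$ where $\xi=2$. The function $1/B$ is continuous on $\cD_2$. By \eqref{eq:D},
\begin{equation}\label{eq:B-lower}
 B\ge c\theta^{3/2}\xi^{1+\sigma}e^{|y|}\ge c\theta^{3/2}\tau^{(1+\sigma)\lambda}e^{|y|}.
\end{equation}

We say that $u$ is \emph{trapped up to} $t_1\in[t_0,0)$ if it exists on $[t_0,t_1]$ and
\begin{align}
 |w|&\le B\quad\text{in }\cD_2\cap\{t\le t_1\},\label{eq:T1}\\
 \|\Pi\widehat w(s)\|&\le1\quad\text{for }s_0\le s\le s_1.\label{eq:T2}
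\end{align}
At $t=t_0$ we have $|w|\le C|t_0|^\nu$ on a fixed ball in $Y$, and $w=0$ in the rest of $\cD_2$. By \eqref{eq:nu} and \eqref{eq:B-lower}, $|w|<B$ at that time. So each of our solutions is trapped up to $t_0$.

In the next three lemmas, $u$ is trapped up to $t_1$ and all assertions concern $t\le t_1$. The estimates are uniform in $\zeta$ and $t_1$.

\begin{lemma}\label{lem:outer}
One has $u\le\overline u$ outside $\cC$, and
\begin{equation}\label{eq:global}
 F(u)\ge c_\theta\min\{1,|x|^2+\tau_++\ell\}\qquad\text{in }\Om .
\end{equation}
In $\cD_3$ one has $|w|\le C|\log\tau|$ and
\begin{equation}\label{eq:Kw}
 |\cK w|\le C\bigl(\Theta|w|+\theta^2\xi^2+\tau^{\kappa/2}\xi\bigr),
 \qquad
 \Theta=\theta\xi+\frac1P\min\Bigl\{1,\frac{|w|+\theta\xi+\tau^{\kappa/2}}Z\Bigr\}.
\end{equation}
\end{lemma}

\begin{proof}
On the closure of $\cC$ we have $|w|\le B\le C\theta^{3/2}\le\theta^{4/3}Z$. By Lemma~\ref{lem:match}, $u<\overline u$ on the lateral boundary of $\cC$, and hence near it. Consider the function equal to $(u-\overline u)_+$ outside $\cC$ and to $0$ in $\cC$. By \eqref{eq:sub}, it is a bounded weak subsolution of a linear heat equation with bounded potential, with the boundary condition of \eqref{eq:P}. It vanishes at $t_0$ by \eqref{eq:data-barrier}, so it vanishes identically. This is the first assertion.

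Next, $F(u)\ge V/2$ in $\cD_3$. This follows from \eqref{eq:convex} in $\cC$, and from Proposition~\ref{prop:barrier}(4) outside $\cC$. Together with \eqref{eq:D} and Proposition~\ref{prop:barrier}(2), we obtain \eqref{eq:global}. We also obtain $0\le\tau^\alpha u\le C|\log\tau|$ in $\cD_3$, which gives the bound on $|w|$.

Put $\psi=w-\theta S\phi$, so that $\cF(\Psi+\psi)=0$. By \eqref{eq:F},
\[
 \cK\psi=\mathsf c\,\psi-\cF(\Psi),\qquad
 \mathsf c=\int_0^1g'(W+\Psi+r\psi)\,dr-g'(W)-a\tau .
\]
At both endpoints of the segment of integration, $F\ge P/2$. Hence $0\le g'=q/F\le2q/P$ on the segment, and $|\mathsf c|\le C/P$. Within distance $cZ$ of $W$ one has $|g''|\le C/(PZ)$. Using \eqref{eq:Psi}, we deduce that
\[
 |\mathsf c|\le\frac CP\min\Bigl\{1,\frac{|\psi|+\tau^{\kappa/2}}Z\Bigr\}\le C\Theta .
\]
Since $\phi\le CZ$, the first of these bounds also gives
\[
 \theta|\mathsf c\,S\phi|\le C\theta\xi\bigl(|w|+\theta\xi+\tau^{\kappa/2}\bigr).
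\]
Now $\cK w=\mathsf c\,w-\theta\mathsf c\,S\phi-\cF(\Psi)+\theta\cK(S\phi)$. Thus \eqref{eq:Kw} follows from Lemmas~\ref{lem:expansion} and~\ref{lem:mode}.
\end{proof}

\subsection{The self-similar region}

\begin{lemma}\label{lem:inner}
If $\|\Pi\widehat w(s)\|=1$, then $\frac d{ds}\|\Pi\widehat w(s)\|^2>0$. Moreover, for each fixed $R$, one has $|w|\le o(1)B$ in $\{|Y|\le R\}$.
\end{lemma}

\begin{proof}
Since $g'(U)=q/V(x,\tau)$, \eqref{eq:K} gives, for $|Y|\le3s$,
\[
 \widetilde w_s-\cL\widetilde w
 =\Bigl(\frac{|t|}\tau\Bigr)^{\alpha+1}\cK w
 +q|t|\Bigl(\frac1{V(x,\tau)}-\frac1{V(x,|t|)}\Bigr)\widetilde w .
\]
The coefficient of $\widetilde w$ on the right is $O(s^me^{-s})$, by \eqref{eq:V} and \eqref{eq:parabolic}. From \eqref{eq:T1} and \eqref{eq:parabolic},
\[
 |w|+\xi\le Ce^{3|Y|}e^{-\lambda s},\qquad
 \Theta\le Ce^{4|Y|}\bigl(e^{-\lambda s}+e^{-\kappa s/2}\bigr).
\]
Since $3\sigma\lambda\le\min\{\lambda,\kappa/2\}$, estimate \eqref{eq:Kw} yields
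\begin{equation}\label{eq:forcing}
 |\widetilde w_s-\cL\widetilde w|\le Ce^{7|Y|}e^{-(1+3\sigma)\lambda s}\qquad(|Y|\le3s).
\end{equation}

To handle the cutoff we need a rough gradient bound. For $|Y|\le3s$, Lemma~\ref{lem:outer} gives
\[
 |u-\ua|\le Cs|t|^{-\alpha},\qquad|(\partial_t-\Delta)(u-\ua)|\le Cs|t|^{-\alpha-1}.
\]
At $t_0$, the gradient of $u-\ua$ in this region is $O(|t_0|^{-\alpha-1/2})$. Apply the local gradient estimate for the heat equation on balls of radius $\sqrt{|t|}$, over the time interval $[\max\{2t,t_0\},t]$. It gives $|\widetilde w|+|\nabla_Y\widetilde w|\le Cs$ for $|Y|\le2s$.

The terms containing derivatives of $\chi(|Y|/s)$ are supported in $s\le|Y|\le2s$. Their $L^2_\rho$ norm is therefore $O(se^{\nu s-s^2/16})$. With \eqref{eq:nu} and \eqref{eq:forcing}, we conclude that
\begin{equation}\label{eq:what}
 \widehat w_s=(\cL+\nu)\widehat w+\mathcal R,
\end{equation}
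where $\|\mathcal R\|=o(1)$ and $\mathcal R=o(1)$ on each fixed ball in $Y$.

Let $c_0>0$ be the distance from $0$ to the spectrum of $\cL+\nu$, and let $\Pi^\perp=\mathrm{Id}-\Pi$. Then
\begin{align*}
 \frac12\frac d{ds}\|\Pi\widehat w\|^2&\ge c_0\|\Pi\widehat w\|^2-o(1)\|\Pi\widehat w\|,\\
 \frac12\frac d{ds}\|\Pi^\perp\widehat w\|^2&\le-c_0\|\Pi^\perp\widehat w\|^2+o(1)\|\Pi^\perp\widehat w\|.
\end{align*}
The first inequality proves the first assertion. The second, with \eqref{eq:T2} and $\|J\zeta\|\le C$, gives $\|\widehat w\|\le C$. The initial value $J\zeta$ is bounded, so the local $L^2$--$L^\infty$ estimate for \eqref{eq:what} gives $|\widehat w|\le C(R)$ for $|Y|\le R$. Hence $|w|\le C(R)|t|^\nu$ there. This is $o(1)B$ by \eqref{eq:nu} and \eqref{eq:B-lower}.
\end{proof}

\subsection{From the self-similar region to the peak}

\begin{lemma}\label{lem:contact}
The inequality \eqref{eq:T1} is strict.
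\end{lemma}

\begin{proof}
Suppose that $|w|=B$ at some point of $\cD_2$. Then $t>t_0$ and $\xi<2$. Moreover $B\le C|\log\tau|$ at this point, by Lemma~\ref{lem:outer}. Hence \eqref{eq:B-lower} gives $|y|\le C_\theta|\log\tau|<\log^2\tau$, and the point is interior to $\cD_2$. One of the two functions $\tau^{-\alpha}(B\pm w)$ vanishes there and is nonnegative nearby for $t\le t_1$. By \eqref{eq:K},
\begin{equation}\label{eq:contact}
 \cK B\le|\cK w|
\end{equation}
at this point. We estimate both sides.

Put
\[
 \Lambda=\frac{\xi G'}G=1+\sigma+\frac\xi{2-\xi},
\]
and note that $\xi^2|G''|\le C\Lambda^2G$. In the variables $(y,z,\tau)$,
\[
 -\tau\partial_\tau\xi=\Bigl(\mu-\frac k2\varpi\Bigr)\xi,\qquad
 \frac{\tau|\nabla_z\xi|^2}{\xi^2}+\frac{\tau|\Delta_z\xi|}\xi\le C\varpi .
\]
The iterated derivatives of $\xi$ by $z\cdot\nabla_z$ and $\tau\partial_\tau$ are $O(\xi)$. As in Lemma~\ref{lem:mode}, it follows that $|\cT B|\le C\tau^\kappa\Lambda^2\jap y^2B$. Therefore
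\[
 \frac{\cK B}B\ge\mu\Lambda-\frac{L\Phi}\Phi-C\Lambda^2\varpi-C\Lambda^2\tau^\kappa\jap y^2 .
\]
If $\xi\le1$, then $\Lambda\le3$. If $\xi\ge1$, then $\varpi\le\tau^\kappa$, and $\Lambda\le C_\theta B\le C_\theta|\log\tau|$ at our point. In either case,
\[
 \frac{\cK B}B\ge\Bigl[\mu(1+\sigma)-\frac{L\Phi}\Phi-C\varpi\Bigr]+\frac{\mu\xi}{2-\xi}-o(1).
\]
By Lemma~\ref{lem:linear}(3), the bracket is at least $\mu\sigma/3$ as soon as $|y|$ or $|z|^2/\tau$ is large. Since $|Y|^2\le|y|^2+|z|^2/\tau$, this is so for $|Y|>R$, with a fixed $R$. Lemma~\ref{lem:inner} excludes $|Y|\le R$. Thus
\begin{equation}\label{eq:KB}
 \frac{\cK B}B\ge\frac{\mu\sigma}4+\frac{\mu\xi}{2-\xi}.
\end{equation}

On the other side, \eqref{eq:B-lower} gives
\[
 \frac{\theta^2\xi^2}B\le C\theta^{1/2},\qquad
 \frac{\tau^{\kappa/2}\xi}B\le C_\theta\tau^{\kappa/2-\sigma\lambda}=o(1).
\]
By \eqref{eq:Kw}, $|\cK w|/B\le C_1\Theta+C\theta^{1/2}+o(1)$, with $C_1$ independent of $\theta$. Choose $R_1$, also independent of $\theta$, such that
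\[
 \frac{C_1}P\le\frac{\mu\sigma}8+\frac{\mu\xi}{2-\xi}
 \qquad\text{if }|y|\ge R_1\text{ or }\xi\ge2-1/R_1 .
\]
In that range we use $\Theta\le2\theta+1/P$. In the complementary range, $|w|=B\le C\theta^{3/2}$, so that $\Theta\le C\theta+o(1)$. In both ranges,
\[
 \frac{|\cK w|}B\le\frac{\mu\sigma}8+\frac{\mu\xi}{2-\xi}+C\theta^{1/2}+o(1).
\]
For small $\theta$, and then small $|t_0|$, this contradicts \eqref{eq:contact} and \eqref{eq:KB}.
\end{proof}

\subsection{The topological argument and the blow-up rate}

\begin{proposition}\label{prop:shoot}
For some $\zeta\in\mathbb B$, the solution is trapped up to every $t_1<0$.
\end{proposition}

\begin{proof}
Let $t_e(\zeta)$ be the supremum of the times up to which $u$ is trapped, and suppose that $t_e(\zeta)<0$ for all $\zeta\in\mathbb B$. Write $s_e=-\log|t_e|$. By \eqref{eq:global} and \eqref{eq:tau-ell}, $u$ is bounded up to time $t_e$. It therefore exists beyond $t_e$, and by continuity it is trapped up to $t_e$.

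By Lemma~\ref{lem:contact}, the maximum of $|w|/B$ on the compact set $\cD_2\cap\{t\le t_e\}$ is less than $1$. So \eqref{eq:T1} remains true slightly beyond $t_e$, for $\zeta$ and for all nearby parameters. It follows that $\|\Pi\widehat w(s_e)\|=1$. By Lemma~\ref{lem:inner}, $\|\Pi\widehat w\|<1$ before $s_e$, and $\|\Pi\widehat w\|>1$ just after $s_e$. Continuous dependence now shows that $t_e$ is continuous on $\mathbb B$.

If $\|\zeta\|=1$, then $t_e=t_0$ and $\Pi\widehat w(s_e)=\zeta$. Thus $\zeta\mapsto\Pi\widehat w(s_e)$ is a retraction of $\mathbb B$ onto its boundary. This contradicts Brouwer's theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the solution given by Proposition~\ref{prop:shoot}. It exists on $[t_0,0)$ and satisfies \eqref{eq:global} there. Since $\ell=|z|^\beta$, this proves (2). With \eqref{eq:tau-ell}, it also gives $F(\|u(t)\|_\infty)\ge c_\theta|t|^\gamma$.

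For the opposite bound, fix $t$. At $z=0$ we have $\xi=|t|^\lambda<1$, while $\xi\to\infty$ as $|z|^m\uparrow|t|$. Choose $z$ with $\xi=1$. By \eqref{eq:D}, $\varpi\le1/2$ there, that is, $\tau\le|z|^2$. Hence
\[
 \tau^{2/\beta}=|z|^2+\tau\le2|z|^2\le2|t|^{2/m},
 \qquad\text{so}\qquad\tau\le C|t|^\gamma .
\]
By \eqref{eq:uapp} and \eqref{eq:T1},
\[
 F\bigl(u(0,z,t)\bigr)=\tau F\bigl(W(0)+O(\theta)\bigr)\le C|t|^\gamma .
\]
So $u$ blows up at $t=0$. After shifting time back, this is \eqref{eq:rate} with $T=|t_0|$.

Finally, let $Y$ stay bounded and let $t\uparrow0$. Then $\tau/|t|\to1$ and $y\to Y'$, while $\Psi$, $S$ and $B$ tend to $0$. Hence $F(u)/|t|\to P(Y')$, which is (3).
\end{proof}

Comparing \eqref{eq:global} with \eqref{eq:rate} also locates the maximum points of $u(\cdot,t)$. As $t\uparrow0$ they satisfy $|x|\le C_\theta|t|^{\gamma/2}$ and $|z|\asymp|t|^{1/m}$, so they lie far outside the self-similar region.

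\section{The threshold property}\label{sec:threshold}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
Here $\alpha=0$, $d=3$ and $F(u)=e^{-u}$. We fix $\theta$ and allow constants to depend on it, but not on $t_0$ or $\vartheta$. Let $u$ be the solution of Proposition~\ref{prop:shoot}, and write $u_0=u(t_0)$.

\emph{Step 1: smallness.} In $\cD_3$ we have $|\nabla_X\tau|\le C\sqrt\tau$. Differentiating \eqref{eq:data} gives
\[
 u_0\le C|\log\tau|,\qquad|\nabla u_0|\le C\tau^{-1/2}|\log\tau|^C .
\]
For fixed $z$, the support of $u_0$ is contained in the ball $|x|\le3\sqrt\tau\log^2\tau$ of $\R^3$. Since $\tau\le|t_0|$, it follows that
\begin{equation}\label{eq:u0}
 \|u_0\|_{H^1}=o(1),\qquad u_0\le|t_0|^{1/2}|x|^{-2}.
\end{equation}
By \eqref{eq:global}, $f(u)\le e^u\le C|x|^{-2}$, and $|x|^{-2}$ is integrable on $\Om$. Integrating the equation gives $\int_\Om u(t)\le\int_\Om u_0+C|t_0|=o(1)$. This proves (1).

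\emph{Step 2: smaller data survive.} Let $u^\vartheta$ be the solution with $u^\vartheta(t_0)=\vartheta u_0$. For $\vartheta\ge1$ it blows up by comparison. Let $0\le\vartheta<1$. By \eqref{eq:Q}, the function $v=e^{-u}\in(0,1]$ solves
\[
 \cQ[v]=j(v),\qquad j(v)=v(1-a\log v),
\]
and $j'\ge-2a$ on $(0,2]$. Put $\epsilon(t)=\epsilon_1e^{-2a(t-t_0)}$ with $0<\epsilon_1\le1$. Then
\[
 \cQ[v+\epsilon]\le j(v)-2a\epsilon\le j(v+\epsilon),
\]
so $-\log(v+\epsilon)$ is a supersolution of \eqref{eq:P}. By the strong maximum principle and Hopf's lemma, $u^\vartheta<u$ on $\overline\Om$ at time $t_0/2$. For small $\epsilon_1$, comparison gives $e^{-u^\vartheta}\ge v+\epsilon$ on $[t_0/2,0)$. Hence $u^\vartheta$ exists beyond $t=0$.

The time slices of $\cC$ shrink to the origin as $t\uparrow0$. Lemma~\ref{lem:outer} therefore gives $e^{-u^\vartheta(\cdot,0)}\ge\underline v(\cdot,0)+\epsilon(0)$. By Proposition~\ref{prop:barrier},
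\[
 \cQ\bigl[\underline v+\epsilon(0)+\eta t/4\bigr]\le0\qquad(0\le t\le t_*).
\]
By comparison, $u^\vartheta$ exists up to $t_*$, and
\begin{equation}\label{eq:after}
 e^{u^\vartheta}\le\frac C{|x|^2+t_+}\qquad\text{in }\Om\times[t_0,t_*].
\end{equation}

\emph{Step 3: decay.} Let $e^{t\Delta}$ be the Neumann heat semigroup. For $0<t\le1$, its kernel is at most $Ct^{-N/2}e^{-|X-X'|^2/(Ct)}$ \cite[Chapter~3]{Davies}. Since $x\in\R^3$, this gives $\|e^{t\Delta}|x|^{-2}\|_\infty\le C/t$. By \eqref{eq:after}, for $0<t\le t_*$ and $t_0\le r<t$,
\[
 \bigl\|e^{(t-r)\Delta}e^{u^\vartheta(r)}\bigr\|_\infty
 \le C\min\Bigl\{\frac1{t-r},\frac1{r_+}\Bigr\}\le\frac Ct .
\]
Put $t_2=|t_0|^{1/2}$. Duhamel's formula, \eqref{eq:sub} and \eqref{eq:u0} give
\[
 \|u^\vartheta(t)\|_\infty\le\frac{Ct_2}t+\frac{C(t+|t_0|)}t\le C\qquad(t_2\le t\le t_*).
\]
Apply Duhamel's formula again at $t_3=t_2^{1/2}$, now using this bound for $r\ge t_2$. We obtain
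\[
 \|u^\vartheta(t_3)\|_\infty\le\frac{Ct_2}{t_3}+Ct_3=o(1),
\]
uniformly in $\vartheta<1$. For small $|t_0|$, the function $u^\vartheta(t_3)$ thus lies strictly below the positive zero of $f$. Since $f$ is negative between its two zeros and $f'(0)=1-a<0$, comparison with the scalar equation gives global existence and exponential decay.
\end{proof}

\section{Concluding remarks and open problems}\label{sec:conclusion}

The construction needs a self-similar solution whose final profile lies below the singular steady state, and one additional space dimension. It does not need the singular steady state to be stable. This is why type II blow-up appears far below the Joseph--Lundgren threshold.

Theorem~\ref{thm:main} does not cover the exponential equation in dimension three, or the powers $p_S<p\le(N+1)/(N-3)$. In these cases no lower dimension is supercritical, and we have no profile to start from. We do not know whether a nonnegative solution of $u_t=\Delta u+e^u$, or of $u_t=\Delta u+u^p$ with $p>5$, can undergo type II blow-up in a bounded domain of $\R^3$.

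A second question concerns the rates. The restriction $\gamma<2$ comes from the condition $\beta<2m-2$. When $\beta=2m-2$, diffusion in $z$ is as strong as the other terms at the peak. Formally, the peak should then be a traveling wave in $\R^{d+1}$ and the exponent should be $\gamma=2-2/m$, in analogy with \cite{AV}. We have not constructed such solutions, and we do not know whether exponents $\gamma\ge2$ occur for the exponential equation when $4\le N\le9$.

\end{document}
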